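\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Vect}{\mathrm{Vect}_\hbar}
\newcommand{\Std}{\mathrm{Std}}
\newcommand{\Bun}{\mathrm{Bun}^0_{\check B}(E)}
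\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\spz}{\operatorname{sp}}
\newcommand{\vt}{\vartheta}

\title{Elliptic geometric Satake with loop rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a simply-laced almost simple complex group $G$ and an elliptic cohomology theory with elliptic curve $E$. Devalapurkar identified a degeneration of the category of torus-equivariant elliptic local systems on the affine Grassmannian $\Gr_G$ with quasicoherent sheaves on the regular locus of $\Bun$. He left open what the dual side should be when loop rotation is included. We show that it is a quantization of this stack, built from the elliptic shuffle algebra of Feigin and Odesskii. The equivalence holds over algebraically closed fields of every characteristic, and over the whole curve of quantization parameters $\hbar\in E$, torsion points included. Its fiber at $\hbar=0$ is Devalapurkar's theorem. We also describe topologically the vector bundles on the entire quantized stack.
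\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Elliptic geometric Satake over the regular locus}

The derived geometric Satake equivalence \cite{BF} and its Iwahori version \cite{ABG} describe equivariant sheaves of vector spaces on $\Gr_G$ through stacks built from the dual group $\check G$. Equivariance for loop rotation quantizes these stacks. The equivariant parameter $\hbar$ becomes the Planck constant of $U_\hbar(\check{\mathfrak g})$, or of the differential operators on $\check G/\check N$ \cite{BF,GR}.

Devalapurkar \cite{Dev} extended the locally constant part of this picture to K-theory and elliptic cohomology. For such a theory $k$, he degenerates the category of equivariant local systems on $\Gr_G$ to a category $\Loc^\gr$ of comodules over the equivariant $k$-homology of $\Gr_G$. The elliptic case of his main theorem reads as follows.

\begin{theorem}[{\cite[Theorem 1.4]{Dev}}]\label{thm:dev}
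Let $G$ be connected, almost simple and simply-laced. Let $k$ be an even periodic $\mathbf E_\infty$-ring with an oriented elliptic curve $E$, and let $F$ be an algebraically closed field over $\pi_0k$. Then
\[
\Loc^\gr_{\check T_c}(\Gr_G;k)\otimes_{\pi_0k}F\simeq\QCoh(\Bun^\reg).
\]
\end{theorem}

Here $\Bun$ is the stack of degree zero $\check B$-bundles on $E$. A bundle is regular if the dimension of its automorphism group is the rank of $G$.

With loop rotation, \cite[Section 8]{Dev} computes the elliptic homology of the affine flag variety as a nil-Hecke algebra. It offers no candidate for the dual side, beyond the expectation that elliptic quantum groups should appear.

\subsection{A loop-rotation equivariant variant}

For an affine open $U\subset E$, bundles with full level structure along $E\setminus U$ form an affine scheme, and $\Bun$ can be glued from these schemes. Their coordinate rings deform to shuffle algebras of theta functions depending on a point $\hbar\in E$. These algebras are a form of the positive half of the elliptic quantum group of $\check G$.

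In Section \ref{sec:FO} we glue their graded modules. The result is an exact category $\Vect(\Bun)$ and an abelian category $\QCoh_\hbar(\Bun)^\heartsuit$, both linear over $\cM=\mathrm{Bun}^0_{\check T}(E)\times E$. An explicit quantum Kostant functor singles out the \emph{irregular} objects. We write $\QCoh_\hbar(\Bun^\reg)$ for the left-completed derived category of the quotient by them. None of these definitions uses $\Gr_G$.

\begin{theorem}\label{thm:main}
Let $G$, $k$ and $F$ be as in Theorem \ref{thm:dev}, with $F$ of any characteristic. There is an exact, colimit-preserving, $\cO_\cM$-linear functor
\[
\kappa:\QCoh_\hbar(\Bun)^\heartsuit\to\bigl(\Loc^\gr_{\check T_c\times S^1_{\mathrm{rot}}}(\Gr_G;k)\otimes_{\pi_0k}F\bigr)^\heartsuit
\]
with the following properties.
\begin{enumerate}
\item[(a)] Its kernel consists of the irregular objects, and it induces an equivalence
\[
\Loc^\gr_{\check T_c\times S^1_{\mathrm{rot}}}(\Gr_G;k)\otimes_{\pi_0k}F\simeq\QCoh_\hbar(\Bun^\reg).
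\]
\item[(b)] It identifies $\Vect(\Bun)$ with the category of standardly filtered comodules (Definition \ref{def:std}). This category contains the elliptic cohomology of every Bott--Samelson variety over $\Gr_G$.
\item[(c)] At $\hbar=0$, the category $\QCoh_\hbar(\Bun)^\heartsuit$ and its regular quotient specialize to the categories of quasicoherent sheaves on $\Bun$ and on $\Bun^\reg$. Thus (a) specializes to Theorem \ref{thm:dev}.
\end{enumerate}
\end{theorem}

The proof uses neither Theorem \ref{thm:dev} nor a Kostant section of $\Bun$. We do not treat groups that are not simply-laced, coefficients in $\pi_0k$ itself, or monoidal structures.

\begin{remark}
The shuffle algebra, and its role as a quantization of moduli of Borel bundles, are due to Feigin and Odesskii \cite{FO1,FO2}. A sheaf version appears in Yang--Zhao \cite{YZ}. Our extension across torsion values of $\hbar$ is modeled on Tsymbaliuk's integral forms \cite{Ts1}. The specializations that define it are the coefficients of the GKLO homomorphisms, as in \cite{Ts2}.

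The closest comparisons with $\Gr_G$ concern ordinary quantum groups. Cautis and Kamnitzer treat $\mathrm{SL}_n$ in K-theory \cite{CK}, while Situ and Losev treat quantum category $\cO$ at roots of unity \cite{Situ,Los}. See also \cite{Low} for the relevant K-theory ring. Part (b) is an elliptic analogue of Fiebig's description of Verma flags by moment graphs \cite{Fie}. Checking such a description in codimension two is an idea from \cite{RSVV,Los}.
\end{remark}

\subsection{Outline}

Section \ref{sec:top} shows that Bott--Samelson varieties generate the topological side. Section \ref{sec:FO} constructs the dual side and a Kostant functor, which depends on auxiliary points of $E$. Section \ref{sec:refl} studies this functor in codimension two, by reflecting to rank at most two. Section \ref{sec:local} deduces part (b) locally. Section \ref{sec:glue} removes the auxiliary points and proves (a) and (b). Section \ref{sec:classical} proves (c).

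\subsection{Notation and terminology}

Everything algebraic, including $E$, is base-changed to $F$. We identify the root systems of $G$ and $\check G$. Write $\Phi$ for the roots, $\alpha_i$ ($i\in I$) for the simple roots and $Q$ for the root lattice, with $(\alpha_i,\alpha_i)=2$. We write $\lambda\le\mu$ if $\mu-\lambda$ is a sum of simple roots.

Until the end of Section \ref{sec:glue}, $G$ is simply connected. Then $\cM=\Hom(Q,E)\times E$. Its points are written $y=(x,\hbar)$, and $x_i=x(\alpha_i)$. ``Generic $\hbar$'' refers to the generic point of the last factor. A complex is connective if it lies in cohomological degrees $\le0$.

For an integral linear form $\ell$ in the coordinates of $E^n$, let $\vt(\ell)$ be the canonical section of $\ell^*\cO(0)$. Trivialize $\cO(0)$ at the origin. By the theorem of the cube, each integral combination $q$ of squares of linear forms determines a line bundle $\Theta(q)$, additively in $q$, with $\Theta(\ell^2)=\ell^*\cO(0)$. A rational section of $\Theta(q)$ is said to have \emph{index} $q$. Put
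\[
[n]!=\prod_{a=1}^n\frac{\vt(a\hbar)}{\vt(\hbar)},\qquad \phi_t(z)=\frac{\vt(z+t)}{\vt(z)}.
\]
A degree one line bundle on $E$ has a single section up to scalars. This gives the following fact.
\begin{itemize}
\item[($\dagger$)] A section in $z_1,\dots,z_n$ of index $2t\sum z_a+\text{const}$, whose only poles are at most simple ones along $z_a=p$, is a multiple of $\prod_a\phi_t(z_a-p)$.
\end{itemize}

\section{Equivariant cohomology of the affine Grassmannian}\label{sec:top}

Let $\widetilde T=\check T\times\mathbf G_m^{\mathrm{rot}}$. If a projective $\widetilde T$-variety $X$ is paved by representations, its equivariant elliptic cohomology is even and locally free. It gives a vector bundle $H^*(X)$ on $\cM$, with dual $H_*(X)$. We use the Thom isomorphism and compatibility with restriction to subgroups; see \cite{Lur} and \cite[Section 3]{Dev}.

The fixed points $t^\lambda\in\Gr_G$ are indexed by $\lambda\in Q$. The invariant curves are the \emph{edges} $e=(\lambda,\lambda+m\beta)$, with $\beta$ a positive root and $m>0$. The affine root of $e$ cuts out the abelian subvariety
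\[
D_e=\{x(\beta)+((\lambda,\beta)+m)\hbar=0\}\subset\cM .
\]
Distinct edges at a vertex have distinct divisors.

For a finite Bruhat-closed set $\Omega\subset Q$, let $Z_\Omega$ be the cohomology of the corresponding union of Iwahori orbits. Induction on the cells gives the Goresky--Kottwitz--MacPherson description (see \cite{HHH})
\begin{equation}\label{eq:gkm}
Z_\Omega=\{(z_\lambda)\in\cO_\cM^\Omega: z_\lambda=z_\mu\text{ on }D_e\text{ for each edge }e=(\lambda,\mu)\}.
\end{equation}
It also shows that the restriction maps between the $Z_\Omega$ are surjective.

The topological category in Theorem \ref{thm:main} is, by definition, that of comodules over the flat coalgebra $C=\operatorname{colim}Z_\Omega^\vee$. It is the left-completed derived category of its heart. The heart consists of the filtered unions of $Z_\Omega$-modules. We say that a comodule has \emph{weight} $\lambda$ if $z$ acts on it by $z_\lambda$.

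\begin{definition}\label{def:std}
A comodule $M$ is \emph{standardly filtered} if it has a finite decreasing filtration with $M^{\ge n}/M^{>n}=\bigoplus_{\mathrm{ht}\,\lambda=n}M_\lambda$, where $M_\lambda$ is a vector bundle of weight $\lambda$. For $\spec R\to\cM$, let $\Std(R)$ be the category of such comodules over $R$.
\end{definition}

\begin{prop}\label{prop:generate}
If $X\to\Gr_G$ is a Bott--Samelson variety, then $H^*(X)$ is standardly filtered. Over any affine open of $\cM$, these comodules generate the abelian category of comodules.
\end{prop}

\begin{proof}
The variety $X$ is smooth and projective with isolated fixed points. Pave it by the attracting cells of a regular dominant coweight. The preimage of each semi-infinite orbit closure is a closed union of cells. So $H^*(X)$ is filtered by line bundles, each of a single weight, with weights of greater height deeper in the filtration. No edge joins two weights of equal height. Hence, on each layer of fixed height, the weight projectors are regular in codimension one by \eqref{eq:gkm}, and so everywhere. This proves the first claim.

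Let $X^\lambda$ be the fiber over $t^\lambda$. It is a closed union of cells for a generic cocharacter that makes $t^\lambda$ repelling. Thus $H_*(X^\lambda)$ is a subbundle of $H_*(X)$. The preimage of the Iwahori orbit of $t^\lambda$ is the product of that orbit with $X^\lambda$. So the Schubert filtration of $H_*(X)$ has subquotients $\gr_\lambda C\otimes H_*(X^\lambda)$.

Write a real affine root as $\gamma=s_1\cdots s_r(\gamma_s)$, where $\gamma_s$ is the simple root of a simple reflection $s$. Let $X'$ be obtained by prefixing $s_1\cdots s_r\,s\,s_r\cdots s_1$ to the word of $X$. For $g$ in the copy of $\mathrm{SU}(2)$ attached to $s$, put
\[
\iota_g:X\to X',\qquad p\mapsto[\dot s_1,\dots,\dot s_r,g,\dot s_r^{-1},\dots,\dot s_1^{-1},p].
\]
The map $\iota_1$ is $\widetilde T$-equivariant and lies over $\Gr_G$. All the $\iota_g$ are $\ker(\gamma)$-equivariant, and $\iota_{\dot s}$ maps $X^\lambda$ to $X'^{s_\gamma\lambda}$. Hence, over the divisor of $\gamma$, the map $\iota_1$ sends $H_*(X^\lambda)$ into $H_*(X'^{s_\gamma\lambda})$.

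Iterate this construction, using every $\gamma$ infinitely often, to get $X_1\to X_2\to\cdots$. Put $H=\operatorname{colim}H_*(X_n)$ and $H_\lambda=\operatorname{colim}H_*(X_n^\lambda)$.

Let $K$ be the residue field at a point $y$. A \emph{block} is a connected component of the graph formed by the edges with $y\in D_e$. By \eqref{eq:gkm}, $C_K$ is a direct sum of coalgebras $C_b$ indexed by the blocks. By construction, the subspace $H_\lambda\otimes K\subset H_K$ is nonzero and depends only on the block $b$ of $\lambda$. Call it $H_b$.

Choose linear retractions $H_K\to H_b$. They induce a filtered comodule map $H_K\to\bigoplus_bC_b\otimes H_b$. It is bijective on each subquotient of the Schubert filtration, so it is an isomorphism.

Let $\cO_\lambda$ be the structure sheaf in weight $\lambda$. We have shown that the map $H_\lambda\to\RHom_C(\cO_\lambda,H)$ is a quasi-isomorphism over every residue field. It is therefore a quasi-isomorphism. Since $H_\lambda$ is flat, induction on cells shows that $\Hom_C(Z_\Omega^\vee,H)$ commutes with base change.

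Now $H_K$ contains $C_K$. So for each closed point $y$ there is a map $Z_\Omega^\vee\to H$ which is injective at $y$. It factors through some $H_*(X_n)$, and the dual map $H^*(X_n)\to Z_\Omega$ is surjective near $y$. The $Z_\Omega$ generate the category, so we are done.
\end{proof}

\section{The Feigin--Odesskii quantization}\label{sec:FO}

\subsection{The shuffle algebra}

Orient the Dynkin diagram. Define bilinear forms on $Q$ as follows: $\langle\alpha_i,\alpha_j\rangle$ is $1$ if $i=j$, is $-1$ if $i\to j$, and is $0$ otherwise; and $\mathsf b(\alpha_i,\alpha_j)=\langle\alpha_i,\alpha_j\rangle^2$. For variables $z,w\in E$ of colors $i,j\in I$, put
\[
\zeta(z,w)=\vt(z-w-\langle\alpha_i,\alpha_j\rangle\hbar)/\vt(z-w).
\]
Let $\lambda\le\mu$ and $\theta=\mu-\lambda=\sum n_i\alpha_i$. Let $E^{(\theta)}=\prod_i\mathrm{Sym}^{n_i}E$, with variables $z_{i,a}$ of color $i$. Put
\[
q_{\lambda\mu}=2\sum_{i,a}z_{i,a}\bigl(x_i+\langle\alpha_i,\lambda\rangle\hbar+\langle\mu,\alpha_i\rangle\hbar\bigr)+\mathsf b(\mu,\theta)\hbar^2 .
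\]
This involves only the sums $\sum_az_{i,a}$, so $\Theta(q_{\lambda\mu})$ is a line bundle on $E^{(\theta)}\times\cM$. The shuffle product of color-symmetric rational sections is
\[
f*g=\sum_{\text{shuffles}}f(z)\,g(z')\prod\zeta(z_{i,a},z'_{j,b}).
\]
It is associative. If $f$ and $g$ have indices $q_{\nu\mu}$ and $q_{\lambda\nu}$, then $f*g$ has index $q_{\lambda\mu}$.

A \emph{string} is a sequence $u,u+\hbar,\dots,u+(m-1)\hbar$ of variables of one color. Divide all the variables into strings of lengths $\mathbf m=(m_s)$, with independent starting points $u_s$. The corresponding \emph{specialization} of $f$ is
\[
\spz_{\mathbf m}f=f|_{\text{strings}}\Big/\prod_s[m_s]! .
\]

\begin{definition}
At generic $\hbar$, let $\cS(\lambda,\mu)$ be the sheaf on $E^{(\theta)}\times\cM$ spanned by the shuffle products of regular local sections in one variable. Extend it to all $\hbar$ by taking those local sections for which no $\spz_{\mathbf m}$ has a pole along a divisor $\hbar=\text{const}$. Put $\cS(\lambda,\mu)=0$ unless $\lambda\le\mu$. Let $\cS_i$ be the part involving only the color $i$, and $\cS_i^+$ its part of positive degree.
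\end{definition}

We record three elementary properties.

\smallskip\noindent\textbf{(S1)} A local section has the form $g/\prod_{i\to j}\prod_{a,b}\vt(z_{i,a}-z_{j,b})$ with $g$ regular. For $i\to j$, the numerator $g$ vanishes on the \emph{wheels}
\[
z_{i,a}=z_{j,b}=z_{i,a'}+\hbar,\qquad z_{j,b}=z_{i,a}=z_{j,b'}-\hbar .
\]
Indeed, poles between variables of the same color cancel by symmetry. Every ordering of the three variables of a wheel contributes a vanishing factor to the numerator.

\smallskip\noindent\textbf{(S2)} The sheaf $\cS(\lambda,\mu)\otimes\Theta(-q_{\lambda\mu})$ is pulled back from a coherent fractional ideal on $E^{(\theta)}\times E$. This ideal depends only on $\theta$ and is invariant under simultaneous translation of the variables. In particular $\cS(\lambda,\mu)$ is flat over $\cM$. By definition, the specializations are jointly injective on each fiber over $\cM$.

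\smallskip\noindent\textbf{(S3)} We have
\[
\spz_{\mathbf m}(f*g)=\sum\spz_{\mathbf m'}(f)\,\spz_{\mathbf m''}(g)\prod\zeta .
\]
The sum runs over the ways of cutting each string into an initial part for $f$ and a final part for $g$. The product runs over pairs of variables, one from each factor, lying on different strings. Indeed, the other shuffles contain a factor $\zeta(z+\hbar,z)=0$, and the factors within one string multiply to $[m]!/([m']!\,[m'']!)$.

It follows that $\cS$ is closed under $*$. Comparing lexicographically leading specializations also shows that $*$ has no zero divisors.

\subsection{Factorization}

Fix a geometric point $y$ of $\cM$. A \emph{cluster} of a colored divisor $D\in E^{(\theta)}$ is a nonzero part of $D$ cut out by one coset of $\Z\hbar$.

For $\lambda<\mu$, let $\cB(\lambda,\mu)$ be the reduced bar complex of $\cS$. Its term in degree $-p$ is the sum, over chains $\lambda=\nu_0<\dots<\nu_p=\mu$, of the pushforwards to $E^{(\theta)}$ of $\cS(\nu_{p-1},\nu_p)\boxtimes\dots\boxtimes\cS(\nu_0,\nu_1)$. Let $\cB_i(\lambda,\mu)$ be the bar complex of $\cS$ as a right $\cS_i$-module, with terms $\cS\boxtimes\cS_i^+\boxtimes\dots\boxtimes\cS_i^+$.

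\begin{lemma}\label{lem:factor}
\leavevmode
\begin{enumerate}
\item[(a)] Suppose $D=D_1+D_2$, where $D_1$ and $D_2$ are unions of clusters. \'Etale locally at $(D_1,D_2,y)$, multiplication is an isomorphism $\cS\boxtimes\cS\to\cS$.
\item[(b)] The complex $R\Gamma(E^{(\theta)},\cB(\lambda,\mu)_y)$ is connective.
\item[(c)] The complex $\cB_i(\lambda,\mu)_y$ is acyclic at each $D$ that has a cluster purely of color $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Addition of divisors is \'etale at $(D_1,D_2)$, and the factors $\zeta$ between $D_1$ and $D_2$ are units. This proves (a) at generic $\hbar$. Up to units, the specializations of an external product are the products of specializations. By (S2), the map in (a) is therefore injective on each fiber $\hbar=\text{const}$. Its cokernel is then both flat and torsion over the $\hbar$-curve, so it vanishes.

Suppose $D$ has $c$ clusters. Rescale each term of a bar complex by the units $\zeta$ between different clusters. By (a), the \'etale stalk at $D$ becomes a graded piece of the bar complex of a tensor product of algebras, with one factor for each cluster. By the Eilenberg--Zilber theorem, it is quasi-isomorphic to the external product of the stalks at the clusters.

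This proves (c), since the one-sided bar complex of $\cS_i$ is acyclic in positive degree. It also shows that the stalk of $\cB$ at $D$ lies in degrees $\le-c$. So $\mathcal H^{-p}(\cB_y)$ is supported on divisors with at most $p$ clusters. Its support has dimension at most $p$, and (b) follows.
\end{proof}

\subsection{Quantum vector bundles}

Let $R$ be a Noetherian ring over $\cM$, and let $U\subset E$ be a nonempty affine open. Let $\cS_R(U)$ be the $R$-linear category with objects $\lambda\in Q$ and morphisms $\Gamma(U^{(\mu-\lambda)}_R,\cS(\lambda,\mu))$.

\begin{definition}
An object of $\Vect(R)$ is a family of finitely generated projective right $\cS_R(U)$-modules $X_U$, compatible with extension of scalars along inclusions of opens. A sequence is exact if it is exact for each $U$. Let $\QCoh_\hbar(R)^\heartsuit$ be the Grothendieck category of left exact functors $\Vect(R)^{\mathrm{op}}\to\mathrm{Ab}$.
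\end{definition}

The representable modules define objects $\Delta_\lambda$. Every $X$ is filtered by the submodules generated in heights $\ge n$. The subquotients are sums of objects $\gr_\lambda X\otimes_R\Delta_\lambda$, with $\gr_\lambda X$ projective over $R$. The \emph{weights} of $X$ are the $\lambda$ that occur.

Put $\RHom(X,Y)=R\lim_U\Hom(X_U,Y_U)$. Its $H^0$ and $H^1$ classify morphisms and extensions. The $U^{(\theta)}$ form an affine cover of $E^{(\theta)}$ closed under intersection, so
\[
\RHom(\Delta_\lambda,\Delta_\mu)=\cA(\lambda,\mu):=R\Gamma(E^{(\mu-\lambda)}_R,\cS(\lambda,\mu)).
\]
Hence $\RHom(X,Y)$ is perfect, has Tor-amplitude $\ge0$, and commutes with base change.

\begin{lemma}\label{lem:proj}
Let $X\in\Vect(R)$.
\begin{enumerate}
\item[(a)] If $\RHom(X,\Delta_\nu)$ is connective for all $\nu<\mu$, then $\RHom(X,\Delta_\mu)$ has Tor-amplitude in $[0,1]$.
\item[(b)] For each $n$ there is an admissible epimorphism $P\to X$ such that $\RHom(P,\Delta_\mu)$ is a projective module in degree $0$ whenever $\mathrm{ht}\,\mu\le n$.
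\end{enumerate}
\end{lemma}

\begin{proof}
For (a), we may assume that $R$ is an algebraically closed field. The bar complex of the left $\cA$-module $\nu\mapsto\RHom(X,\Delta_\nu)$ has value $(\gr_\mu X)^\vee$ at $\mu$, as one sees by filtering $X$. It contains $\RHom(X,\Delta_\mu)$ as a subcomplex. By the K\"unneth formula, the quotient is filtered by the complexes $R\Gamma(\cB(\nu,\mu))\otimes\RHom(X,\Delta_\nu)$ with $\nu<\mu$. These are connective by Lemma \ref{lem:factor}(b), which proves (a).

For (b), we form universal extensions as in \cite{DR}. Start with $P=X$. Run, by increasing height, through the finitely many $\mu$ of height $\le n$ that lie above a weight of $X$. At each step, replace $P$ by its extension by $\Delta_\mu^{\oplus m}$ defined by generators of $H^1\RHom(P,\Delta_\mu)$. By (a), this makes $\RHom(P,\Delta_\mu)$ connective, hence projective. The complexes for earlier weights do not change.
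\end{proof}

\begin{lemma}\label{lem:basechange}
For a Noetherian $R$-algebra $R'$, the category $\QCoh_\hbar(R')^\heartsuit$ is that of $R'$-modules in $\QCoh_\hbar(R)^\heartsuit$.
\end{lemma}

\begin{proof}
Left exact functors are the additive sheaves for the topology of admissible epimorphisms. Given $Y\in\Vect(R')$, take $P$ as in Lemma \ref{lem:proj}(b) with $n$ large. Then $\mathrm{Ext}^1(P_{R'},Y)=0$. If $Y$ comes from $R$, then $\Hom(P,Y)$ commutes with base change. By induction on the filtration, every object over $R'$ is covered by one from $R$. Every cover of an object from $R$ is refined by a cover from $R$. Finally, $\Vect(R)\otimes_RR'\to\Vect(R')$ is locally full and locally faithful. The comparison lemma for sites now applies.
\end{proof}

These categories therefore glue over the affine opens of $\cM$. This defines $\Vect(\Bun)$ and $\QCoh_\hbar(\Bun)^\heartsuit$.

\subsection{The Kostant functor}

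For $u\in E^I$, let $\spz_u$ be the specialization with a single string of each color $i$, starting at $u_i$. Over a field, call $u$ \emph{general} for $y=(x,\hbar)$ if no difference $u_i-u_j$ with $i\ne j$ lies in the subgroup generated by $\hbar$ and the $x_l$. By (S1) and the definition of $\cS$, the map $\spz_u$ is regular at such points $(y,u)$.

\begin{construction}\label{con:kostant}
Let $R_y$ be the local ring of $\cM\times E^I$ at the generic point of $\{y\}\times E^I$. It is regular and faithfully flat over $\cO_{\cM,y}$, and $u$ is general at each of its points. For a morphism $f:\lambda=\sum\lambda_i\alpha_i\to\mu=\sum\mu_i\alpha_i$ of $\cS_{R_y}(U)$, put
\[
\kappa_y(f)=\spz_{(u_i-\mu_i\hbar)}(f)\Big/\prod_{i\to j}\ \prod_{0<a\le\mu_i}\ \prod_{\lambda_j<b\le\mu_j}\zeta(u_i-a\hbar,u_j-b\hbar).
\]
A product with reversed bounds means the inverse product. By (S3), $\kappa_y(f*g)=\kappa_y(f)\kappa_y(g)$. So the index of $\kappa_y(f)$ has the form $r_\mu-r_\lambda$, and we trivialize the line bundles $\Theta(r_\lambda)$ over $R_y$. Extension of scalars gives an exact functor $\kappa_y$ from $\Vect(R_y)$ to free $R_y$-modules, with $\kappa_y(\Delta_\lambda)=R_y$.

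Extend $\kappa_y$ by colimits. An object of $\QCoh_\hbar(\Bun)^\heartsuit$ is \emph{irregular} if every $\kappa_y$ kills it.
\end{construction}

\section{Reduction to small rank}\label{sec:refl}

Call $y$ \emph{nondegenerate} if $\spz_u$ is injective on $H^0(\cA(\lambda,\mu)\otimes K)$ for all $\lambda,\mu$, all fields $K$ over $y$, and all general $u\in E^I(K)$.

\begin{theorem}\label{thm:codim2}
Let $y\in\cM$ have residue field $K$.
\begin{enumerate}
\item[(a)] Suppose $y$ has codimension $\le1$ and $\lambda<\mu$. Over $\cO_{\cM,y}$, the complex $\cA(\lambda,\mu)$ is $K[-1]$ if $e=(\lambda,\mu)$ is an edge with $y\in D_e$. It is zero otherwise.
\item[(b)] If $y$ has codimension $\le2$, then it is nondegenerate.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rmk:Pe}
Part (a) determines $\Vect$ in codimension one. At the generic point of $D_e$, choose a nonzero morphism $f_e:\Delta_\lambda\otimes K\to\Delta_\mu\otimes K$. It is unique up to a scalar. Let $P_e\subset\Delta_\lambda\oplus\Delta_\mu$ be the preimage of its graph. This extension represents the Bockstein of $f_e$, which generates $\mathrm{Ext}^1$. Each weight lies on at most one edge with a given divisor. Hence, at a height one prime of a smooth $\cM$-scheme, every object is a direct sum of objects $\Delta_\lambda$ and $P_e$. Moreover,
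\begin{equation}\label{eq:Pe}
\kappa_y(P_e)=\{(r,r'):r'=\kappa_y(f_e)\,r\text{ on }D_e\}.
\end{equation}
\end{remark}

The proof of Theorem \ref{thm:codim2} rests on two calculations and a symmetry.

\begin{lemma}\label{lem:rank1}
Let $\mu=\lambda+n\alpha_i$ with $n>0$, and put $t=x_i+((\lambda,\alpha_i)+n)\hbar$.
\begin{enumerate}
\item[(a)] At generic $\hbar$, the complex $\cA(\lambda,\mu)$ is locally isomorphic to $\cO_{\{t=0\}}[-1]$.
\item[(b)] It is acyclic at every point where $x_i\notin\Z\hbar$.
\item[(c)] At every point $(y,u)$, the map $\spz_u$ is injective on $H^0(\cA(\lambda,\mu)\otimes K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work with the single color $i$.

(a) We claim that $\cS(\lambda,\mu)=\Theta(q_{\lambda\mu})$. Since $\hbar$ is not torsion, the points of any divisor can be ordered so that no numerator $\vt(z_a-z_b-\hbar)$ with $a<b$ vanishes. The claim then follows because symmetrizing $f/\prod_{a<b}(z_a-z_b)$, in local coordinates, produces every symmetric function. The sum map $\mathrm{Sym}^nE\to E$ is a projective bundle. So $\cA(\lambda,\mu)$ is locally the cohomology of the Poincar\'e bundle $\Theta(2tz)$, which is $\cO_{\{t=0\}}[-1]$.

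(b) By induction on $n$ and Lemma \ref{lem:proj}(a), $\cA(\lambda,\mu)$ is a two-term complex of free modules over the local ring at the point. It suffices to check that its determinant is a unit at the height one primes. At generic $\hbar$, this is (a). At the generic point of a divisor $\hbar=\text{const}$, we have $nt\ne0$. The translation invariance in (S2) identifies the constant bundle on $E$ with fiber $H^*(\cA\otimes K)$ with its twist by the nontrivial bundle $\Theta(2ntz)$. So this cohomology vanishes.

(c) Let $R$ be the local ring of $\cM\times E^I$ at $(y,u)$. Take $U=E\setminus\{p\}$ for a general $p\in E(F)$. The formula of Construction \ref{con:kostant} defines a functor $\kappa$ over $R$ on objects with weights among $\lambda_a=\lambda+a\alpha_i$, $0\le a\le n$. Let $\varphi_a:\lambda_{a-1}\to\lambda_a$ be the section $\phi_{t_a}(z-p)$ of the appropriate index, rescaled so that $\kappa(\varphi_a)=1$. Put $g_a=\varphi_a*\dots*\varphi_1$, with $g_0=1$.

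By (a) and (b), Remark \ref{rmk:Pe} applies to these objects. On the divisor of $e=(\lambda_a,\lambda_b)$, the product $\varphi_b*\dots*\varphi_{a+1}$ is constant by ($\dagger$). So it can serve as $f_e$. Then $\kappa(f_e)=1$ and $f_e*g_a=g_b$ on $D_e$.

Over the fraction field of $R$, define a natural transformation $\eta_X:\kappa(X)\to X_U(\lambda)$ by sending $1\in\kappa(\Delta_{\lambda_a})$ to $g_a$. By \eqref{eq:Pe}, it is regular at height one primes. Since $X_U(\lambda)$ is flat, it is regular.

Now let $f:\Delta_\lambda\otimes K\to\Delta_\mu\otimes K$ be a morphism over the residue field. By Lemma \ref{lem:proj}(b), its composite with some admissible epimorphism $P\to\Delta_\lambda$ lifts to $R$. Naturality of $\eta$ gives $f|_U=\kappa(f)g_n$. So $\kappa(f)=0$ implies $f|_U=0$, and then $f=0$ by (S2).
\end{proof}

\begin{lemma}\label{lem:A2}
In type $A_2$, every point with generic $\hbar$ is nondegenerate.
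\end{lemma}

\begin{proof}
Let $1\to2$, with variables $z_1,\dots,z_n$ of color $1$ and $w_1,\dots,w_N$ of color $2$. By Lemma \ref{lem:rank1} we may assume $n,N>0$. Let $f$ be a nonzero global section, with numerator $g$.

If the $w$'s form a string ending at $v$, the wheel conditions remove every pole except $z_a=v$. By ($\dagger$),
\begin{equation}\label{eq:string}
f|_{w\text{-string}}=c(v)\prod_a\phi_t(z_a-v),\qquad t\in x_1+\Z\hbar .
\end{equation}
Here $c$ is a regular section of a degree zero line bundle. So it is either zero or nowhere zero. In the second case $\spz_uf\ne0$ for all general $u$. It remains to show that \eqref{eq:string} is not identically zero.

Let $m$ be maximal such that the restriction $g_m$ of $g$ to $\{z_b=w_b:b\le m\}$ is nonzero. By the wheel conditions and maximality, $g_m$ vanishes on the divisors
\[
z_a=w_b-\hbar\ \ (b\le m<a),\qquad w_a=w_b+\hbar\ \ (b\le m,\ a\ne b),\qquad z_a=w_{a'}\ \ (a,a'>m).
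\]
These account for the whole degree of $g_m$ in each variable: $N$ in $z_a$ and $n$ in $w_a$ for $a>m$, and $n+N-2$ in $w_b$ for $b\le m$. So they form its whole divisor.

Consider a point with $z_b=w_b=v+b\hbar$ for $b\le m$, with the other $w$'s equal to $v,v-\hbar,\dots$, and with the other $z$'s generic. The functions $A_b=\vt(z_b-w_b)$ and $B_b=\vt(w_{b+1}-z_b-\hbar)$ are part of a system of local coordinates. If $m=0$, then $g$ is nonzero at this point and we are done. Otherwise $g_m$ is a unit times $B_1\cdots B_{m-1}$.

By the wheel conditions, each monomial in the Taylor series of $g$ contains one of any two consecutive terms of $A_1,B_1,A_2,\dots,B_{m-1},A_m$. The only such monomial of degree $\le m-1$ is $B_1\cdots B_{m-1}$. So the lowest-order term of $g$ is a nonzero multiple of it. On the locus where the $w$'s form a string, the $B_b$ remain independent coordinates. Hence $g$ does not vanish identically there.
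\end{proof}

The symmetry is conjugation by a non-integral power of a simple generator. It is an elliptic form of the constructions of Malikov--Feigin--Fuchs \cite{MFF} and of the dynamical Weyl group \cite{EV}.

\begin{prop}\label{prop:reflect}
Suppose $x_i\notin\Z\hbar$ at $y$. Then $\cA(\lambda,\mu)\simeq s_i^*\cA(s_i\lambda,s_i\mu)$ over $\cO_{\cM,y}$ for all $\lambda,\mu$. Moreover, $y$ is nondegenerate if and only if $s_iy$ is.
\end{prop}

\begin{proof}
We work over $\cO_{\cM,y}$, and trivialize multiplicatively the bundles $\Theta(q)$ for forms $q$ in $x$ and $\hbar$.

An arrow $j\to l$ can be reversed as follows. Multiply by $\prod\zeta(z_{j,a},z_{l,b})^{-1}$, and shift by $\hbar$ all variables on the $l$-side of the tree. This respects products, and it changes specializations only by units and shifts. So we may assume that all arrows at $i$ point away from $i$.

Call the variables of color $i$ the $z$'s, and all others the $w$'s. Let $\pi$ be the projection that forgets the $z$'s. Put $t_\lambda=x_i+(\lambda,\alpha_i)\hbar$.

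\emph{Step 1: the pushforward.} By Lemma \ref{lem:rank1}(b), $R\pi_*\cS=R\pi_*\cB_i$. By Lemma \ref{lem:factor}(c), on the support of the cohomology of $\cB_i$ each $z$ has the form $w+a\hbar$. The integers $a$ are bounded, because the support has finitely many components. So this support is finite over the space of $w$'s.

Thus $R\pi_*\cS$ is connective. It is therefore a sheaf $\cV$, and
\[
\cV\cong\pi_*(\cS/\cS*\cS_i^+).
\]
The sheaves $\cV(\lambda,\mu)$ are closed under $*$, and $\cA=R\Gamma(\cV)$.

Let $\xi$ be a point of the space of $w$'s. Choose an affine open $U'$ containing its coordinates, and an affine open $U$ containing $U'+a\hbar$ for the finitely many relevant $a$. Let $S$ and $V$ denote sections with $z\in U$ and $w\in U'$, in degrees $\le\mu-\lambda$. Then $S=V\oplus S*S_i^+$, and by induction
\begin{equation}\label{eq:SV}
S=V*S_i .
\end{equation}
Call a product \emph{mixed} if both of its factors involve some $w$. By \eqref{eq:SV}, a mixed product in $S$ is congruent modulo $S*S_i^+$ to a sum of mixed products in $V$. This gives the following.
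\begin{itemize}
\item[($\ddagger$)] If mixed products generate $\cS$ along $\pi^{-1}(\xi)$, then mixed products generate $\cV$ at $\xi$.
\end{itemize}

\emph{Step 2: generic $\hbar$.} Here ($\ddagger$) applies as soon as there are two $w$'s. So $\cV$ is generated as an algebra by its part with a single $w$, say of color $j$.

If $j$ is not adjacent to $i$, there are no poles, so no $z$ can occur. If $j$ is adjacent to $i$, then by ($\dagger$) a section is a multiple of $\prod_{a\le n}\phi_t(z_a-w)$, with $t=t_\lambda+n\hbar$. Since $t\notin\Z\hbar$, the wheel condition forces $n\le1$. The generators with source $\lambda$ are therefore the sections $g(w)\psi$, with $\psi$ as in this table:
\[
\begin{array}{l|c|c}
\text{degree}&\psi&\psi'\\\hline
\alpha_j,\ j\text{ not adjacent to }i&1&1\\
\alpha_j,\ j\text{ adjacent to }i&1&\phi_{\hbar-t_\lambda}(z-w)\\
\alpha_i+\alpha_j,\ j\text{ adjacent to }i&\phi_{\hbar+t_\lambda}(z-w)&1
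\end{array}
\]
The generators of $s_i^*\cV(s_i\lambda,s_i\mu)$ are the sections $g(w)\psi'$, with the same $g$. Indeed, in the row of degree $\beta$, the $w$-dependent part of the index of $g$ is $2w(x(\beta)+(\lambda,\beta)\hbar+\hbar)$, which is invariant under $s_i$.

Let $e_l$ be the constant $[l]!$ in $l$ variables of color $i$. On the divisor $t_\lambda=l\hbar$ with $l\gg0$, write $t_\mu=m\hbar$. There we have
\begin{equation}\label{eq:conj}
\psi*e_l=e_m*\psi'.
\end{equation}
In the first row this is clear. In the other two, the sides are proportional by ($\dagger$). By (S3), their specializations to one $z$-string starting at $u$ agree: both equal $1$ in the second row, and both equal $\phi_{(l+1)\hbar}(u-w)$ in the third.

By associativity, \eqref{eq:conj} extends to words $\Psi$ in the generators, where we label the $w$'s and shuffle only the $z$'s. Suppose $\sum g_a(w)\Psi_a=0$. The terms $g_a\Psi'_a$ have equal indices on infinitely many divisors $t_\lambda=l\hbar$, and hence everywhere. On almost all of these divisors $e_m*\sum g_a\Psi'_a=0$, so $\sum g_a\Psi'_a$ vanishes there by (S3). The divisors are Zariski dense, so $\sum g_a\Psi'_a=0$.

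Thus $\psi\mapsto\psi'$ extends to a multiplicative map $\sigma:\cV(\lambda,\mu)\to s_i^*\cV(s_i\lambda,s_i\mu)$. By symmetry it is an isomorphism.

Let $\spz^u$ specialize only the $z$'s, to one string starting at $u$. Apply it to $f*e_l=e_m*\sigma f$ and use density again. This gives
\begin{equation}\label{eq:spsigma}
\spz^u(f)=\spz^{u+t_\mu}(\sigma f)\prod_{w\text{ adjacent to }i}\phi_{t_\mu}(u-w).
\end{equation}

\emph{Step 3: all $\hbar$.} We show that $\sigma$ preserves the conditions defining $\cS$, by induction on the number of $w$'s. Let $\xi$ be the generic point of a locus on which $\hbar$ is constant and the $w$'s form strings of given lengths. Let $f\in\cV_\xi$. We must show that the specializations of $\sigma f$ with these $w$-strings have no pole.

If there are at least two strings, they lie in different clusters. Then Lemma \ref{lem:factor}(a) and ($\ddagger$) reduce us to the inductive hypothesis.

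Suppose there is one string. We may assume that its color is adjacent to $i$. As in \eqref{eq:string}, the specialization of $\sigma f$ to it has the form $c\prod_{a\le n}\phi_t(z_a-v)$. Its further specializations in the $z$'s are units times $c/\prod[m_s]!$. Since $\prod[m_s]!$ divides $[n]!$, they are all regular as soon as the one for a single $z$-string is. That one is regular by \eqref{eq:spsigma}.

The same argument applies to $\sigma^{-1}$. So $\sigma$ is an isomorphism over $\cO_{\cM,y}$, and $R\Gamma(\sigma)$ is the required quasi-isomorphism. If $u$ is general, the product in \eqref{eq:spsigma} is a unit, and $u$ stays general when $u_i$ is shifted by $t_\mu$. This proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codim2}]
Let $\Phi_y=\{\beta\in\Phi:x(\beta)\in\Z\hbar\}$. Its rank is at most the codimension of $y$, and is smaller unless $\hbar$ is generic. So it is empty or of type $A_1$, $A_1\times A_1$ or $A_2$. In each case it contains all the roots in its span. Hence $\Phi_y=\Phi\cap v^\perp$ for some real vector $v$.

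If $(v,\alpha_i)<0$, then $\alpha_i\notin\Phi_y$, and Proposition \ref{prop:reflect} lets us apply $s_i$ to $y$, $v$, $\lambda$ and $\mu$. Both assertions are invariant under this operation. After finitely many steps $v$ is dominant, and $\Phi_y$ is spanned by a set $J$ of simple roots.

If $\cA(\lambda,\mu)$ is nonzero at $y$, then $\lambda\le\mu$, so $(v,\mu-\lambda)\ge0$. The same argument with $-v$ gives the opposite inequality. So $\mu-\lambda$ involves only colors in $J$.

If $|J|\le1$, the theorem follows from Lemma \ref{lem:rank1}. If $|J|=2$, then $\hbar$ is generic. Type $A_2$ is Lemma \ref{lem:A2}. Type $A_1\times A_1$ follows from Lemma \ref{lem:rank1} and the K\"unneth formula.
\end{proof}

\section{The local equivalence}\label{sec:local}

\begin{theorem}\label{thm:local}
For every $y\in\cM$, the functor $\kappa_y$ lifts to an equivalence $\Vect(R_y)\simeq\Std(R_y)$.
\end{theorem}

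\begin{proof}
Write $R=R_y$ and $\kappa=\kappa_y$. A prime of $R$ of height $h$ lies over a point of $\cM$ of codimension at most $h$.

Over the fraction field, each $X$ is canonically $\bigoplus\gr_\lambda X\otimes\Delta_\lambda$, by Theorem \ref{thm:codim2}(a). Let $z\in Z_\Omega$ act on the summand of weight $\lambda$ by $z_\lambda$. By \eqref{eq:gkm} and \eqref{eq:Pe}, this preserves $\kappa(X)$ at height one primes, and hence everywhere. So $\kappa(X)\in\Std(R)$.

We have $\kappa(f_e)\ne0$ by Theorem \ref{thm:codim2}(b). By Remark \ref{rmk:Pe}, a generic morphism is therefore regular at a height one prime exactly when its image under $\kappa$ is. On both sides, regularity can be checked at height one primes. So $\kappa$ is fully faithful.

We prove essential surjectivity by induction on the number of weights. Consider
\[
0\to\kappa(Y)\to M\to\kappa(X)\to0,
\]
where $X$ is a sum of copies of $\Delta_\lambda$, and the weights of $Y$ differ from $\lambda$ and have height $\ge\mathrm{ht}\,\lambda$. Let $L$ be the cone of
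\[
\RHom(X,Y)\to\Hom_R(\kappa X,\kappa Y).
\]
Then $H^0(L)$ classifies extensions of $X$ by $Y$ together with an $R$-linear splitting of their image under $\kappa$.

The perfect complex $L$ has Tor-amplitude $\ge-1$, and $H^{-1}(L)=0$. At primes of height $\le2$ it has Tor-amplitude $\ge0$, by nondegeneracy and the filtration of $Y$. At such a prime, $H^0(L)$ is the kernel of a map of free modules. At any other prime, it is the quotient of such a kernel by a free submodule, whose depth is at least $3$. So $H^0(L)$ has depth at least $\min(2,\mathrm{ht}\,\mathfrak p)$ at each prime $\mathfrak p$. Hence it is reflexive.

Choose an $R$-linear splitting of $M$. Let $\varphi$ be its difference from the generic splitting by weights. Then $\varphi$ lies in the generic fiber of $H^0(L)$, and it determines $M$. It suffices to show that $\varphi\in H^0(L)$, which we may check at height one primes.

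By \eqref{eq:gkm}, the component of $\varphi$ of weight $\mu$ can have a pole only along $D_e$ for an edge $e=(\lambda,\mu)$, and this pole is at most simple. Since $\kappa(f_e)\ne0$, all such poles are realized by the extensions $P_e$.
\end{proof}

\section{Globalization}\label{sec:glue}

We now descend the functors $\kappa_y$ to $\cM$. Fix the morphisms $f_e$ of Remark \ref{rmk:Pe}.

\begin{definition}
A \emph{gluing datum} consists of line bundles $\cK_\lambda$ on $\cM$, together with an isomorphism $\epsilon_e:\cK_\lambda|_{D_e}\to\cK_\mu|_{D_e}$ at the generic point of $D_e$ for each edge $e=(\lambda,\mu)$. A \emph{frame} at $y$ is a family of generators $g_\lambda$ of $\cK_\lambda\otimes R_y$ such that $\epsilon_e(g_\lambda)=\kappa_y(f_e)g_\mu$ whenever $y\in D_e$.
\end{definition}

A gluing datum defines a functor $\kappa$ from $\Vect(\Bun)$ to reflexive comodules. In codimension $\le1$, it sends $\Delta_\lambda$ to $\cK_\lambda$ and $P_e$ to the preimage of the graph of $\epsilon_e$. By \eqref{eq:Pe}, a frame at $y$ gives an isomorphism $\kappa\otimes R_y\cong\kappa_y$.

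\begin{prop}\label{prop:glue}
There is a functor $\kappa$ from $\Vect(\Bun)$ to comodules, compatible with restriction to opens of $\cM$, such that $\kappa\otimes R_y\cong\kappa_y$ for every $y$, after a faithfully flat extension of $R_y$.
\end{prop}

We need two lemmas. For $\nu\in Q$, let $D_\nu$ be the reduced union of the $D_e$ over the edges joining $\nu$ to a Bruhat-smaller vertex. These edges correspond to the weights of the Iwahori orbit of $t^\nu$.

\begin{lemma}\label{lem:pic}
In types $D$ and $E$, the restriction $\Pic(\cM)\to\Pic(D_\nu)$ is surjective.
\end{lemma}

\begin{proof}
The weights of the orbit span the same lattice as the $m$ simple affine roots that occur in a reduced word for $\nu$. Hence $\cM=A\times A'$ and $D_\nu=D\times A'$, where $A=E^m$ and $D\subset A$ is ample. These $m$ roots form a connected subdiagram containing the affine node.

If $m\le3$, this subdiagram is a chain with the affine node at one end. The orbit is then the open cell of $\mathbf P^m$, and $D$ is the union of the coordinate divisors in suitable coordinates. Let $p_j$ be the projection onto the $j$th component of $D_\nu$. For a line bundle $\cN$ on $D_\nu$, the bundle $\prod_j(1-p_j^*)\cN$ has compatible trivializations on the components, so it is trivial. Expanding the product expresses $\cN$ through restrictions from $\cM$.

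If $m\ge4$, we use the Grothendieck--Lefschetz theorem \cite[Expos\'es X--XII]{SGA2} in the following form. Let $D$ be an ample effective divisor on a smooth projective variety $A$ of dimension $\ge4$. If $H^j(D,\cO(-nD))=0$ for $j=1,2$ and all $n>0$, then $\Pic A\cong\Pic D$.

On an abelian variety, in any characteristic, $\cO(-nD)$ has cohomology only in top degree. So the hypothesis holds over every extension of $F$. For the same reason, $H^j(A,\cO)\cong H^j(D,\cO)$ for $j\le1$. The map of Picard schemes is thus bijective on geometric points and on tangent spaces, and its source is smooth. It is therefore an isomorphism. Taking $A'$-valued points proves the lemma.
\end{proof}

Let $\Omega$ and $\Omega\cup\{\nu\}$ be finite Bruhat-closed sets. Suppose we have a gluing datum on $\Omega$, with a frame $(g_\lambda)$ at $y\in D_\nu$. For an edge $e$ joining $\nu$ to $\lambda\in\Omega$, define
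\[
h_e=\kappa_y(f_e)^{-1}g_\lambda\quad\text{if }\lambda<\nu,\qquad h_e=\kappa_y(f_e)g_\lambda\quad\text{if }\lambda>\nu .
\]
This is a rational section of $\cK_\lambda$ on $D_e\times E^I$. A generator $g_\nu$ completes the frame exactly when it corresponds to $h_e$ under $\epsilon_e$ for each $e$.

\begin{lemma}\label{lem:cocycle}
The functions $h_e(u)/h_e(u')$ glue to a unit on $D_\nu\times E^I\times E^I$ at the generic point of $\{y\}\times E^I\times E^I$.
\end{lemma}

\begin{proof}
We prove this over the local ring $R$ at the generic point of the diagonal of that fiber, which suffices.

Let $B$ be the cohomology of a Bott--Samelson resolution of the Schubert variety of $\nu$. The weight $\nu$ occurs in $B$ once. The open cell gives a line subbundle of $B$ of weight $\nu$. Its restriction to the fixed point over $t^\nu$ is multiplication by the equation of $D_\nu$. By Theorem \ref{thm:local}, $B\otimes R_y=\kappa_y(X)$, and this subbundle comes from a morphism $j:\Delta_\nu\to X$.

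Pull $X$ back to $R$ along the first projection. Applying the Kostant functors at $u$ and at $u'$ gives modules $B_1=B\otimes R$ and $B_2$. The two functors agree over the residue field, so $j$ gives a subbundle of both.

Identify the generic fibers of $B_1$ and $B_2$, using $g_\lambda(u)$ and $g_\lambda(u')$ in weights $\lambda\in\Omega$ and the identity in weight $\nu$. At height one primes the two lattices then agree, except along the components $D_e$ of $D_\nu$. There $B_2$ is obtained from $B_1$ by multiplying the $\nu$-component by a lift of $\rho_e=(h_e(u)/h_e(u'))^{\pm1}$. The sign does not depend on $e$.

The quotients of $B_1$ and $B_2$ by $j$ are free and agree in codimension one. So they are equal. Hence the image of $1\in B_1$ lifts to an element of $B_2$. Write the $\nu$-component of this lift as $r$ times that of $1$. At height one primes, we see that $r$ is regular and that $r=\rho_e$ on each $D_e$. So $r\in R$ glues the $\rho_e$. Exchanging $u$ and $u'$ shows that their inverses glue as well.
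\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:glue}]
Suppose first that $G$ has type $D$ or $E$. We construct a gluing datum one vertex at a time, in such a way that every frame on $\Omega$ extends to $\Omega\cup\{\nu\}$.

Choose a frame at $y\in D_\nu$, and put $h=(h_e)$. By Lemma \ref{lem:cocycle}, for a general $u_0\in E^I(F)$ the tuple $h$ is a unit of $\cO_{D_\nu}\otimes R_y$ times $h(u_0)$. The frame and this relation persist on a Zariski neighborhood of $y$.

Two frames differ by a unit of $Z_\Omega\otimes R_y$. It lifts to $Z_{\Omega\cup\{\nu\}}\otimes R_y$, so it changes $h$ by a unit of $\cO_{D_\nu}\otimes R_y$. By faithful flatness, any two tuples $h(u_0)$ then differ by a unit of $\cO_{D_\nu}$. They are therefore the local generators of a line bundle $\cN$ on $D_\nu$, identified with $\cK_\lambda$ at the generic point of each $D_e$.

By Lemma \ref{lem:pic}, $\cN$ extends to a line bundle $\cK_\nu$ on $\cM$. These identifications define the $\epsilon_e$, and any lift of $h$ extends the frame.

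In type $A$, embed the Dynkin diagram in one of type $D$. The sheaves $\cS(\lambda,\mu)$ with weights in the smaller root lattice are pulled back along the projection $\cM_D\to\cM_A$. Pull an object back to $\cM_D$, apply the functor for type $D$, and restrict to the section on which the additional $x_j$ vanish. The formula of Construction \ref{con:kostant} is compatible with these operations, so the result has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a) and (b)]
Let $\spec R\subset\cM$ be an affine open. On both sides, morphisms and extensions commute with flat base change. So Theorem \ref{thm:local} and Proposition \ref{prop:glue} show that $\kappa:\Vect(R)\to\Std(R)$ is exact and is an equivalence. Together with Proposition \ref{prop:generate}, this proves (b).

Recall the Gabriel--Popescu theorem \cite{GP}. If a small full additive subcategory generates a Grothendieck category, then the restricted Yoneda functor to additive presheaves is fully faithful, and its left adjoint is exact. By Proposition \ref{prop:generate}, this applies to $\Std(R)$.

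The presheaves $\Hom_C(\kappa(-),M)$ are left exact on $\Vect(R)$. Hence the extension of $\kappa$ to $\QCoh_\hbar(R)^\heartsuit$ is exact and has a fully faithful right adjoint. Both adjoints commute with Zariski localization, so the same holds over $\cM$. Thus the category of comodules is the Serre quotient by $\ker\kappa$. By Proposition \ref{prop:glue}, this kernel consists of the irregular objects. Passing to left-completed derived categories proves (a).

Finally, let $G$ be arbitrary, with coweight lattice $\Lambda$. The components of $\Gr_G$ are the translates of the neutral one by $t^\nu$, for representatives $\nu$ of $\Lambda/Q$. The homology of such a component is the pullback of $C$ along the isogeny
\[
\Hom(\Lambda,E)\times E\to\Hom(Q,E)\times E,\qquad(x,\hbar)\mapsto(x|_Q+(\nu,-)\hbar,\ \hbar).
\]
On the dual side, the objects are indexed by $\Lambda$, and $\cS(\nu+\lambda,\nu+\mu)$ is defined as the pullback of $\cS(\lambda,\mu)$ along the same map. By Lemma \ref{lem:basechange}, both abelian categories are obtained from those above by taking modules over the same finite flat algebra. Vector bundles and standardly filtered comodules are the filtered objects whose graded pieces are projective over that algebra. So (a) and (b) hold for $G$.
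\end{proof}

\section{The classical limit}\label{sec:classical}

We now set $\hbar=0$, so that $\zeta=1$. We may again assume that $G$ is simply connected, and we work over an affine open $\spec R$ of $\Hom(Q,E)$. The category $\cS_R(U)$ then amounts to a commutative $Q$-graded algebra $S(U)$.

Let $N$ be the twist of $\check N$ by the universal $\check T$-bundle, whose simple root line bundles are $L_i=\Theta(-2x_iz)$. Then $\Bun$ is the quotient by $\check T$ of the stack of $N$-torsors. Let $Y_U$ classify $N$-torsors trivialized on the formal neighborhood of $\Sigma=E\setminus U$. It is an inverse limit of iterated affine space bundles over $R$. Put $A(U)=\cO(Y_U)$.

\begin{theorem}\label{thm:classical}
There are isomorphisms of graded algebras $S(U)\cong A(U)$, compatible with inclusions of opens.
\end{theorem}

We embed both algebras in a common one. Trivialize the canonical bundle of $E$, and let $X_i$ denote the simple root subgroups. Take distinct colored points $u_s\in U$, and elements $a_s\in L_i|_{u_s}$, where $i$ is the color of $u_s$. Reglue the trivial torsor at each $u_s$ by $X_i(a_s/(z-u_s))$. We call the result an \emph{elementary} point of $Y_U$.

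Restricting $f\in A(U)$ to elementary points gives a family $\hat f$ of polynomials in the $a_s$. For $f\in S(U)$, put $\hat f=\sum_{\mathbf m}\spz_{\mathbf m}(f)\prod a_s^{m_s}$. By (S2) and (S3), this is an algebra map, injective on every fiber over $R$.

\begin{lemma}\label{lem:dense}
The map $f\mapsto\hat f$ is also injective on every fiber of $A(U)$.
\end{lemma}

\begin{proof}
We work over an algebraically closed field. The loop group of $N$ at $\Sigma$ acts transitively on $Y_U$, and it is generated by the elements $X_i(r)$. Take an elementary point. By Riemann--Roch, $r$ can be approximated to any order by a rational section that vanishes at the $u_s$ and has only simple poles in $U$. For such a section, $X_i(r)$ takes the given point to another elementary point. So elementary points surject onto each finite-level quotient of $Y_U$. These quotients are reduced.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classical}]
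We show that the two images coincide. Both algebras are flat and embed fiberwise. So it suffices to compare them over the fraction field of $R$. We use induction on the height of the degree $\theta$.

First let $\theta=n\alpha_i$. By Serre duality, $A(U)^\theta=\mathrm{Sym}^n\Gamma(U,L_i^{-1})$, and its image is the part of $S(U)^\theta$ generated in degree $\alpha_i$. So $\cS_i$ contains, up to twist, the sheaf of $\mathfrak S_n$-coinvariants of the pushforward of $\cO_{E^n}$. Twist it by the bundle induced from a line bundle of degree $d\gg0$ on $E$. Its Euler characteristic is then $\binom{d+n-1}{n}$. By flatness in $\hbar$ and the proof of Lemma \ref{lem:rank1}(a), $\cS_i$ has the same Hilbert polynomial. So the two sheaves are equal. Write $S_i=A_i$ for the common subalgebra.

For any other $\theta>0$, choose $i$ with $(\theta,\alpha_i)>0$. Given an elementary point, let $r$ be the unique rational section of $L_i$ whose polar parts are the data of color $i$. For $u_s$ of color adjacent to $i$, put $b_s=a_sr(u_s)$.

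Let $P$ be the algebra of families which depend on the data of color $i$ only through the $b_s$, polynomially. The values $r(u_s)$ and any finite jet of $r$ at $\Sigma$ can be prescribed independently. So the multiplication map on $P\otimes A_i$ is injective.

Let $N'$ be the kernel of $N\to L_i$, and define $Y'_U$ using $N'$. Changing the generic trivialization by $X_i(r)$ identifies $Y_U$ with $Y'_U\times\spec A_i$. For an elementary point, the resulting $N'$-torsor depends only on the $a_s$ of colors other than $i$, the $b_s$, and their positions. Hence
\[
A(U)=V'\cdot A_i,\qquad V':=\cO(Y'_U)=A(U)\cap P .
\]
Conjugation by a lift of $s_i$ identifies $V'^{\,\theta}$ with $s_i^*V'^{\,s_i\theta}$. It exchanges $a_s$ and $b_s$, up to a sign depending only on the degree.

For $S(U)$, let $V$ be as in the proof of Proposition \ref{prop:reflect}. Since $\hbar=0$, equation \eqref{eq:SV} holds with $U'=U$. We claim that $V\subset P$, and that $\sigma$ exchanges $a_s$ and $b_s$, up to a constant depending only on the degree.

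The induction in Step 3 of that proof reduces the claim to a single $w$-string of adjacent color and length $m$. There \eqref{eq:string} and the multinomial theorem show that the corresponding term of $\hat f$ is a multiple of $a_s^{m-n}b_s^n$. By \eqref{eq:spsigma}, that of $\widehat{\sigma f}$ is the same multiple of $a_s^nb_s^{m-n}$, up to a sign and a power of $\vt(x_i)$ determined by $m$ and $n$. This proves the claim, and gives
\[
S(U)=V\cdot S_i,\qquad V=S(U)\cap P .
\]

The degree $s_i\theta$ has smaller height, so $V^{s_i\theta}=V'^{\,s_i\theta}$ by induction. Exchanging $a_s$ and $b_s$ gives $V^\theta=V'^{\,\theta}$. With the inductive hypothesis in the degrees $\theta-n\alpha_i$, this yields $S(U)^\theta=A(U)^\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
The maps from the schemes $Y_{E\setminus\{p\}}$ to the stack of $N$-torsors are fpqc covers, and $Y_U$ is their fiber product over $p\in\Sigma$. By descent and Theorem \ref{thm:classical}, $\Vect(R)$ is the category of vector bundles on $\Bun_R$. Trivializing bundles at the origin presents this stack as the quotient of an affine scheme by $\check B$. So its vector bundles generate its quasicoherent sheaves. It follows that $\QCoh_\hbar(R)^\heartsuit=\QCoh(\Bun_R)^\heartsuit$. By Lemma \ref{lem:basechange}, this is the fiber at $\hbar=0$.

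Both $\kappa$ and its right adjoint preserve the objects scheme-theoretically supported at $\hbar=0$. So $\kappa$ remains a Serre quotient there. The functor $\kappa_y$ becomes pullback along an elementary point $\spec R_y\to\Bun$. This map is flat, because $\kappa$ is exact.

The fiber of $\Bun$ over a closed point $x$ is smooth and irreducible, of dimension $-\mathrm{rank}\,G$. By flatness, the closed point of $\spec R_y$ maps to its generic point. Rational functions on the fiber therefore give endomorphisms of the one-dimensional comodule $\kappa(\cO)|_x$, so they are constant. By Rosenlicht's theorem, the generic point is a single open orbit. By the dimension count, it is the unique regular bundle over $x$.

Thus the images of the flat maps from the $\spec R_y$ cover exactly the open substack $\Bun^\reg$. The kernel of $\kappa$ consists of the sheaves that vanish there, and the quotient is $\QCoh(\Bun^\reg)^\heartsuit$. Taking left-completed derived categories gives Theorem \ref{thm:dev}.
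\end{proof}

\end{document}
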